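\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\So}{\mathring{S}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}

\title[Spherical vesicles for a Coulomb interaction]{Bending energy and minimality of spherical shells for an isoperimetric problem with an exterior Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

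\begin{document}
\begin{abstract}
We study the sum of the perimeter of a set $E\subset\R^3$ and of the least Coulomb energy obtained by placing an equal volume of opposite charge outside $E$. This is the Ohta--Kawasaki model for amphiphiles. We prove that at large volume the renormalized energy $\Gamma$-converges, at smooth surfaces, to a Canham--Helfrich bending energy. We then show that for every sufficiently large volume the unique minimizer is a spherical shell.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the shape of large membranes in a variational model for the self-assembly of amphiphilic molecules. A set $E$ of hydrophobic tails pays for its perimeter, and a non-local term ties it to a disjoint set $F$ of heads with the same volume. In the model of Peletier and R\"oger \cite{PR} this term is a Wasserstein distance. For that model, Candau-Tilh and Goldman \cite{CG} proved that minimizers always exist and are balls when the perimeter dominates. Membranes appear in the opposite regime. We treat this regime in $\R^3$ for the Coulomb interaction, which is both the linearization of $W_2^2$ and the interaction of the Ohta--Kawasaki theory \cite{OK}. We thus set
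\begin{equation}\label{def:N}
 \cN(E)=\inf_{\substack{|F\cap E|=0\\ |F|=|E|}}\ \iint\frac{(\chi_E-\chi_F)(x)\,(\chi_E-\chi_F)(y)}{4\pi|x-y|}\,dx\,dy
\end{equation}
and consider
\begin{equation}\label{minprob}
 \inf_{|E|=m}\E(E),\qquad \E(E)=\tfrac43P(E)+\cN(E).
\end{equation}
By scaling, this amounts to minimizing $P+\lambda\cN$ among sets with the volume of the unit ball, with $\lambda=\frac{9m}{16\pi}$. The factor $\frac43$ is chosen so that the best flat layer has thickness $2$ and energy $2$ per unit volume. We write
\[
 \D(E)=\E(E)-2|E|.
\]

Our first main result identifies $\D$ with a bending energy. For an integral $2$-varifold $V$ with second fundamental form $\II\in L^2$ in the sense of Hutchinson \cite{Hut} and mean curvature $H=\operatorname{tr}\II$, let
\[
 \cF(V)=\int\Big(\frac25|H|^2+\frac2{15}|\II|^2\Big)\,d\|V\|.
\]
On a smooth surface with Gauss curvature $K$, this is the Canham--Helfrich energy $\int\frac8{15}H^2-\frac4{15}K$. To a set $E_\eps$ of volume $2\eps^{-2}$ we associate the probability measure $\vartheta_\eps=\frac1{2\eps}\chi_{\eps E_\eps}dx$.

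\begin{theorem}\label{thm:gamma}
Let $\eps\to0$ along a sequence.
\begin{itemize}
\item[(i)] Assume that $|E_\eps|=2\eps^{-2}$ and $\sup_\eps\D(E_\eps)<\infty$. If $\vartheta_\eps$ converges weakly-$*$, then the limit is the weight of an integral varifold $V$ with second fundamental form in $L^2$ and no boundary, and
\[
 \liminf_{\eps\to0}\D(E_\eps)\ge\cF(V).
\]
After suitable translations, $\vartheta_\eps$ always has a subsequence with a non-zero limit.
\item[(ii)] For every smooth closed embedded surface $\Sigma$ of area one, there are sets with $|E_\eps|=2\eps^{-2}$ such that $\vartheta_\eps\rightharpoonup\mathcal H^2|_\Sigma$ and $\D(E_\eps)\to\cF(\Sigma)$.
\end{itemize}
\end{theorem}

No structure is assumed in (i). The difficulty is that the Coulomb energy has no transport rays, on which the analysis in \cite{PR,LPR} is based. We use instead an exact formula which writes $\D$ as a sum of non-negative terms (Proposition \ref{prop:identity}). One of these terms controls the curvature of the equipotential surfaces, and these surfaces converge to $2V$.

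Our second main result solves \eqref{minprob} for large volumes.

\begin{theorem}\label{thm:shell}
There exists $m_0>0$ such that for every $m\ge m_0$, problem \eqref{minprob} has a unique minimizer up to translations, and this minimizer is a spherical shell $\{R_1<|x|<R_2\}$. As $m\to\infty$ we have $R_2-R_1\to2$ and
\[
 \min_{|E|=m}\E(E)=2m+\frac{112\pi}{15}+o(1).
\]
\end{theorem}

\begin{remark}
The threshold $m_0$ comes from a compactness argument and is not explicit. We do not construct recovery sequences for singular varifolds, and we only consider heads and tails of equal density.
\end{remark}

As for the minimality of the ball in \cite{CG}, we follow the scheme of Cicalese and Leonardi \cite{CL}: first regularity, then a second order estimate. Here, however, one cannot expand the energy around a fixed shell, since a priori a minimizer may deviate from it by much more than its thickness. We compare instead the curvature of the equipotential surface through a point with the curvature found, in a radial solution, where the electric field has the same strength. The first order terms are removed by a Gauss--Bonnet formula weighted by the field strength (Proposition \ref{prop:key}). The remaining terms are controlled through the rigidity estimate of De Lellis and M\"uller \cite{DM1,DM2}.

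\medskip
\textbf{Related results in the literature.}
Van Gennip and Peletier \cite{vGP} studied energies of the type \eqref{minprob} for copolymer blends. They treated the one-dimensional problem and obtained energy bounds in higher dimension. Bonacini, Kn\"upfer and R\"oger \cite{BKR} analyzed the inner problem \eqref{def:N} and proved that the optimal $F$ screens $E$ perfectly. The closest work is that of Du, Scott and Xu \cite{DSX}. From the asymptotics of radial candidates and from simulations, they conjectured, for a range of head-to-tail volume ratios, that large minimizers are spherical vesicles and that the limit energy is of Helfrich type. Our theorems confirm this for the ratio one.

For the Wasserstein interaction, existence is studied in \cite{BCL,CG,NTV} and the planar bending limit is obtained in \cite{PR}. The paper \cite{LPR} gives a lower estimate and recovery sequences in $\R^3$. For the periodic Ohta--Kawasaki energy with equal volume fractions, the optimality of flat lamellae was recently proved by Reggiani \cite{Reg} in dimensions up to seven, and a calibration approach is given in \cite{Cal}. The bound $\D\ge0$ is the counterpart of these results, and we claim no priority for the use of a calibration at this leading order. Proposition \ref{prop:identity} is a weighted Bochner formula of a kind familiar from \cite{SZ,CM}.

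\section{The non-local energy}
We omit the measure in volume and surface integrals, and write $|\Sigma|$ for the area of a surface $\Sigma$. The first statement is essentially contained in \cite{BKR}.

\begin{proposition}\label{prop:pot}
Let $|E|<\infty$. The functional $\mathcal J_E(u)=\int(4\chi_E-2)u-|\nabla u|^2$ has a unique maximizer $u_E$ among non-negative functions in $L^1\cap H^1$. It belongs to $W^{2,p}$ for $1<p<\infty$, and is positive a.e. in $E$. The set $F=\{u_E>0\}\setminus E$ satisfies $|F|=|E|$ and
\[
 -\Delta u_E=\chi_E-\chi_F,\qquad \cN(E)=\mathcal J_E(u_E)=\int|\nabla u_E|^2 .
\]
Moreover:
\begin{itemize}
\item[(i)] $u_{E'}\le u_E+C|E'\setminus E|^{2/3}$ and $\cN(E')\le\cN(E)+4\int_{E'\setminus E}u_{E'}$;
\item[(ii)] if $u_E(x)>0$ and $|B_s(x)\cap E|=0$, then $\sup_{B_s(x)}u_E\ge s^2/6$;
\item[(iii)] $\cN(E\cup E')=\cN(E)+\cN(E')$ if $\operatorname{dist}(E,E')\ge C|E\cup E'|^{1/3}$.
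\end{itemize}
\end{proposition}

\begin{proof}
Since $\int_Eu\le C|E|^{5/6}\|\nabla u\|_2$, there is a unique maximizer $u$. It solves an obstacle problem with bounded data. Hence $u\in W^{2,p}_{\rm loc}$ and $-\Delta u\ge2\chi_E-1$, with equality in $\{u>0\}$. As $\Delta u=0$ a.e. in $\{u=0\}$, we get $u>0$ a.e. in $E$, and the equation follows. Testing it with large cut-offs and using $u\in L^1$ gives $|F|=|E|$. Thus $u$ is the Newtonian potential of $\chi_E-\chi_F$, and $\mathcal J_E(u)=\int|\nabla u|^2$ is the Coulomb energy of this charge. For any other admissible $F'$, the Coulomb energy is at least $\int2(\chi_E-\chi_{F'})u-|\nabla u|^2\ge\mathcal J_E(u)$.

Let $v\le C|E'\setminus E|^{2/3}$ be the Newtonian potential of $2\chi_{E'\setminus E}$. The function $u_{E'}-u_E-v$ vanishes at infinity and is subharmonic where it is positive, so it is non-positive. Together with $\mathcal J_E(u_{E'})\le\cN(E)$, this gives (i). Point (ii) is the maximum principle for $u_E-|\cdot-x|^2/6$ in $B_s(x)\cap\{u_E>0\}$. By (i) and (ii), $u_E$ vanishes at distance larger than $C|E|^{1/3}$ from $E$, which gives (iii).
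\end{proof}

Existence and quasi-minimality follow by arguments close to those of \cite{CG}.

\begin{proposition}\label{prop:exist}
For every $m>0$ the infimum $I(m)$ in \eqref{minprob} is attained. If $E$ is a minimizer and $E\Delta E'$ is contained in a unit ball, then
\[
 P(E)\le P(E')+C\big(1+I(m)/m+\|u_E\|_\infty\big)|E\Delta E'|.
\]
\end{proposition}

\begin{proof}
By scaling, $I(t^3m)\le\max(t^2,t^5)I(m)$. With $L=2I(m)/m$, it follows that $\mathcal G(E)=\E(E)+L\big||E|-m\big|\ge I(m)$, with strict inequality if $|E|\ne m$. Let $E_k$ minimize $\mathcal G$ among subsets of $B_k$. Neither $P$ nor $\cN$ increases under intersection with $B_k$, so $\mathcal G(E_k)\to I(m)$.

Since $\cN$ is monotone, $P(E_k)\le P(E_k\setminus B)+L|E_k\cap B|$ for every ball $B$. This gives lower density estimates, so $E_k$ is covered by a number of unit balls independent of $k$. By Proposition \ref{prop:pot} (iii), we may translate distant groups of these balls into a fixed bounded set without changing $\mathcal G(E_k)$. An $L^1$ limit of the resulting sets minimizes $\mathcal G$, and hence solves \eqref{minprob}. The last claim follows from $\mathcal G(E)\le\mathcal G(E')$ and Proposition \ref{prop:pot} (i).
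\end{proof}

Let now $E$ and $F$ be disjoint sets of equal finite volume with $P(E)<\infty$. Put $\Omega=E\cup F$ and $w=\chi_E-\chi_F$, and let $\nu$ be the outer normal of $E$. A \emph{screened field} is a gradient field $\sigma$ which belongs to $W^{1,p}$ for $1<p<\infty$, vanishes a.e. outside $\Omega$, and satisfies $\dv\sigma=w$. Any screened field satisfies $\cN(E)\le\int|\sigma|^2$. The main example is $\sigma=-\nabla u_E$.

Since $w\neq0$ in $\Omega$, we have $\sigma\ne0$ a.e. in $\Omega$. We write
\[
 r=|\sigma|,\qquad n=\sigma/r,\qquad \Pi={\rm Id}-n\otimes n,
\]
and decompose the symmetric matrix $A=D\sigma$ as
\[
 A=\alpha\,n\otimes n+b\otimes n+n\otimes b+rS,\qquad b\perp n,\quad S=\Pi S\Pi .
\]
Thus $S$ is the second fundamental form of the equipotential surfaces. We denote by $H$, $K$ and $\So$ its trace, determinant and trace-free part on $n^\perp$. Then
\begin{equation}\label{eq:basic}
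 \dv n=H,\qquad \nabla r=\alpha n+b,\qquad \alpha=w-rH,\qquad H^2=4K+2|\So|^2 .
\end{equation}
Finally we set $f_0(r)=r-r^3/3$.

\begin{proposition}\label{prop:identity}
Let $f\in C^{1,1}_{\rm loc}([0,\infty))$ coincide with $f_0$ on $[0,1]$. Let $g=f/r-f'$ and $h=r^{-2}\int_0^rsg(s)\,ds$. For every screened field,
\begin{multline}\label{eq:identity}
 \frac43P(E)+\int r^2-2|E|=2\int_{\partial^*E}\Big(\frac23-f(r)\,n\cdot\nu\Big)+\int_\Omega\big(f'(r)-1+r^2\big)\\
 +\int_\Omega r^2\big((g-h)H^2+h|S|^2\big)+g|b|^2 .
\end{multline}
\end{proposition}

\begin{proof}
The field $f(r)n$ is bounded, continuous and in $W^{1,1}$. Its divergence is $f'w+grH$ in $\Omega$ and zero outside, and has integral zero. Therefore
\[
 2\int_{\partial^*E}f(r)\,n\cdot\nu=\int w\dv(f(r)n)=\int_\Omega f'+wgrH .
\]
By mollification, $\dv(w\sigma-A\sigma)=w^2-|A|^2$ in the sense of distributions. Since $h(r)\in W^{1,p}$ and $2h+rh'=g$, we obtain from \eqref{eq:basic}
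\begin{equation}\label{eq:null}
\begin{aligned}
 \dv\big(h(w\sigma-A\sigma)\big)&=h\big(2\alpha rH+r^2H^2-r^2|S|^2-2|b|^2\big)+rh'\big(\alpha rH-|b|^2\big)\\
 &=wgrH-r^2\big((g-h)H^2+h|S|^2\big)-g|b|^2 .
\end{aligned}
\end{equation}
This also has integral zero. We conclude using $|\Omega|=2|E|$.
\end{proof}

We will use two choices of $f$. For $f=f_0$ we have $g=\frac23r^2$ and $h=\frac16r^2$, and the right-hand side of \eqref{eq:identity} becomes
\begin{equation}\label{eq:poly}
 2\int_{\partial^*E}\Big(\frac23-f_0(r)\,n\cdot\nu\Big)+\int_\Omega\frac7{12}r^4H^2+\frac16r^4|\So|^2+\frac23r^2|b|^2 .
\end{equation}
The second choice is given by $f'=(r-1)(r-2)$ on $[1,2]$ and $f'=0$ on $[2,\infty)$. For $r>0$ it satisfies
\begin{equation}\label{eq:f}
 0<f\le\tfrac23-c\min\big((r-1)^2,1\big),\qquad f'-1+r^2\ge\tfrac12(r^2-1)_+,\qquad g\ge h>0 .
\end{equation}
To check $g\ge h$ for $r\ge1$, note that $r^2(g-h)=2\int_0^rsf'\,ds-r^2f'$ and $\int_0^1sf'=-\int_1^2sf'=\frac14$. With this $f$ and $\sigma=-\nabla u_E$, every integrand on the right of \eqref{eq:identity} is non-negative. Their sum defines the \emph{deficit measure} $\mu$ of $E$, whose total mass is $\D(E)$.

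\begin{remark}
Applying $\D\ge0$ to the dilates of $E$ gives $P(E)^2\cN(E)\ge\frac23|E|^3$. This is the Coulomb analogue of the interpolation inequality in \cite{CG}. By Theorem \ref{thm:gamma} (ii), the constant is sharp.
\end{remark}

\section{Convergence to the bending energy}
From now on $u=u_E$, $\sigma=-\nabla u$, $\Omega=\{u>0\}$ and $\Sigma_s=\{u=s\}$. The potential of the flat layer $\{|t|<1\}$ is
\[
 U(t)=1-\tfrac12t^2\quad\text{for }|t|\le1,\qquad U(t)=\tfrac12(2-|t|)_+^2\quad\text{for }|t|\ge1 .
\]
It satisfies $|U'|=\bar r(U)$, where $\bar r(s)=\sqrt{2\min(s,1-s)}$. Note that $\int_0^1\bar r^3=\frac25$.

\subsection{The profile of the potential}
We first show that the same relation holds approximately wherever $\mu$ is small. We use the function
\[
 z=u-\tfrac12r^2+(r^2-1)\chi_E,
\]
which vanishes identically for the flat layer.

\begin{lemma}\label{lem:profile}
Let $|E|\ge1$ and $\D(E)\le\Lambda$. With constants depending only on $\Lambda$:
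\begin{itemize}
\item[(i)] $\|u\|_\infty+\|\sigma\|_{W^{1,6}(B_2(x))}+P(E,B_1(x))\le C$ for every $x$, and $\int|z|\le C|E|^{5/6}$;
\item[(ii)] for every $\eta>0$ there are $L,\delta>0$ such that $\mu(B_L(x))\le\delta$ implies
\[
 \int_{B_1(x)}|z|\le\eta\qquad\text{and}\qquad\big|r^2-2\min(u,1-u)\big|(x)\le\eta .
\]
\end{itemize}
In particular, the last inequality holds outside $N(\eta,\Lambda)$ unit balls.
\end{lemma}

\begin{proof}
By \eqref{eq:f}, $\int_{B_3(x)}r^2\le C$. Since $|\Delta u|\le1$, interior estimates bound $\sigma$ in $W^{1,6}(B_2(x))$, and hence in $C^{0,1/2}$. Therefore
\begin{equation}\label{eq:mu}
 C\mu\ge\big(r^4|S|^2+r^2|b|^2+(r^2-1)_+\big)dx+(r-1)^2\,\mathcal H^2|_{\partial^*E}.
\end{equation}
For a cut-off $\varphi$ between $B_1(x)$ and $B_2(x)$ we have $\frac43\int_{\partial^*E}\varphi\le\Lambda+2\int_E\dv(\varphi f(r)n)\le C$. This is the perimeter bound.

The absolutely continuous part of $Dz$ is $w(A\sigma-w\sigma)=wr(b-rHn)$, and its singular part is $(r^2-1)D\chi_E$. By \eqref{eq:mu} and the Cauchy--Schwarz inequality,
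\[
 |Dz|(B_1(x))\le C\mu(B_1(x))^{1/2},\qquad |Dz|(\R^3)\le C|E|^{1/2}.
\]
Let $\bar z(x)$ be the mean of $z$ on $B_1(x)$. Then $\bar z\in L^2$ and $|\nabla\bar z(x)|\le C\mu(B_1(x))^{1/2}$, so that $\|\bar z\|_6\le C\|\nabla\bar z\|_2\le C$. As $z=0$ a.e. outside $\Omega$,
\[
 \int|z|\le\|z-\bar z\|_1+|\Omega|^{5/6}\|\bar z\|_6\le C|E|^{5/6}.
\]
Next, $|\bar z(x)|\le C\int|\nabla\bar z(y)|\,|x-y|^{-2}dy$. We split this integral at $|x-y|=L-1$ and use Poincar\'e's inequality to get, for $L\ge2$,
\[
 \int_{B_1(x)}|z|\le CL\,\mu(B_L(x))^{1/2}+CL^{-1/2}.
\]
This gives the bound on $u$ and the first inequality in (ii). The second one follows from
\[
 \big|r^2-2\min(u,1-u)\big|\le2|z|+2(r^2-1)_+,
\]
because the left-hand side is bounded in $C^{0,1/2}$. Finally, there are at most $\Lambda/\delta$ disjoint balls $B_L(x)$ with $\mu(B_L(x))>\delta$, which gives the last claim.
\end{proof}

\subsection{The lower bound}
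We prove a localized form of Theorem \ref{thm:gamma} (i). The use of level sets and Fatou's lemma is borrowed from the theory of phase transitions, see \cite{Ton}.

\begin{proposition}\label{prop:liminf}
Theorem \ref{thm:gamma} (i) holds. Moreover, if $\mu_\eps$ is the deficit measure of $E_\eps$, then for every non-negative $\varphi\in C_c(\R^3)$,
\begin{equation}\label{eq:liminf}
 \liminf_{\eps\to0}\int\varphi(\eps x)\,d\mu_\eps\ge\int\varphi\,\Big(\frac25|H|^2+\frac2{15}|\II|^2\Big)d\|V\|.
\end{equation}
\end{proposition}

\begin{proof}
Fix $0<\eta<\tau<\frac14$ and let $T=[\tau,1-\tau]$. Constants may depend on $\eta$ and $\tau$. By Lemma \ref{lem:profile}, there is a smooth function $0\le\zeta\le1$ with $|\nabla\zeta|\le C$, equal to $1$ outside a bounded number of unit balls, on whose support $|r^2-2\min(u,1-u)|\le\eta$.

On $\{u\in T\}\cap\operatorname{spt}\zeta$ we thus have $r^2\ge\tau$. There the level sets $\Sigma_s$ are uniformly $C^{1,1/2}$ surfaces, and so have bounded area in each unit ball. For a.e. $s$ they are of class $W^{2,2}$, with second fundamental form $S$. By \eqref{eq:mu} and the coarea formula, $\kappa_\eps(s)=\int_{\Sigma_s}\zeta|S|^2$ satisfies $\int_T\kappa_\eps\le C$.

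\medskip
\emph{Step 1. Area of the level sets.} Let $\varphi\in C^1$ be bounded with bounded gradient, and let $\varphi_\eps=\zeta\,\varphi(\eps\,\cdot)$. We claim that, uniformly for $s\in T$,
\begin{equation}\label{eq:area}
 \eps^2\int_{\Sigma_s}\varphi_\eps-2\int\varphi\,d\vartheta_\eps\to0 .
\end{equation}
The divergence theorem for $\varphi_\eps n$ gives, for $s,s'\in T$,
\[
 \Big|\int_{\Sigma_s}\varphi_\eps-\int_{\Sigma_{s'}}\varphi_\eps\Big|\le\int_{\{u\in T\}}|\nabla\varphi_\eps|+|\varphi_\eps H|\le C\eps^{-1}.
\]
So it suffices to consider $s=\frac12$. Taking $\varphi=1$ and using the coarea formula, we also see that $\int_{\Sigma_s}\zeta\le C\eps^{-2}$ for all $s\in T$. The divergence theorem for $\varphi_\eps\sigma$ gives
\[
 \int_{\Sigma_{1/2}}r\varphi_\eps=\int_{\{u>1/2\}}w\varphi_\eps+O(\eps^{-1}).
\]
Lemma \ref{lem:profile}, applied with an arbitrarily small $\eta'$, shows that $\int_{\Sigma_{1/2}}\zeta|r-1|=o(\eps^{-2})$. On $E_\eps\Delta\{u>\frac12\}$ we have $|u-\frac12|\le|z|+(r^2-1)_+$. Hence, for every small $\eta'$,
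\[
 \big|E_\eps\Delta\{u>\tfrac12\}\big|\le\big|\{|u-\tfrac12|<\eta'\}\big|+\frac{C}{\eta'}\eps^{-5/3}\le C\eta'\eps^{-2}+\frac C{\eta'}\eps^{-5/3}.
\]
This volume is therefore $o(\eps^{-2})$, and \eqref{eq:area} follows.

\medskip
\emph{Step 2. The limit varifold.} Let $\vartheta_\eps\rightharpoonup\vartheta$. Consider a level $s\in T$ and a subsequence along which the level sets are $W^{2,2}$ and $\kappa_\eps(s)$ is bounded. By Fatou's lemma such a subsequence exists for a.e. $s$. Let $V_\eps$ be the varifold of $\eps\Sigma_s$ with density $\zeta(\cdot/\eps)$. Up to extraction, $V_\eps$ converges to a varifold $V'$, whose weight is $2\vartheta$ by \eqref{eq:area}.

The second fundamental forms of $\eps\Sigma_s$ are bounded in $L^2(V_\eps)$. The integration by parts formula which defines curvature varifolds holds for $V_\eps$ up to an error of order $\eps\int_{\Sigma_s}|\nabla\zeta|\le C\eps$. By the compactness and lower semicontinuity theorem for measure-function pairs \cite[Theorem 4.4.2]{Hut}, $V'$ satisfies this formula exactly, with $\II\in L^2(V')$. Moreover, for $Q(S)=\frac12H^2+\frac16|S|^2$ and $0\le\varphi\in C_c(\R^3)$,
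\begin{equation}\label{eq:lsc}
 \int\varphi\,Q(\II)\,dV'\le\liminf_{\eps\to0}\int_{\Sigma_s}\varphi_\eps\,Q(S).
\end{equation}
Testing the first variation of $V'$ with $x-x_0$, cut off at a small scale, shows that $\vartheta$ has no atoms.

After a further extraction, every compact set which avoids a certain finite set is contained in $\{\zeta(\cdot/\eps)=1\}$ for small $\eps$. Away from this finite set, $V'$ is integral by Allard's compactness theorem \cite{SimB}. By a theorem of White \cite{Wh}, if integral varifolds without boundary mod $2$ converge with locally bounded first variation, then the associated flat chains mod $2$ converge to the chain of the limit. Here these chains are the boundaries of the sets $\eps\{u>s\}$, whose volume tends to zero. So $V'$ has even multiplicity. Since there are no atoms, $V'=2V$ in all of $\R^3$, with $V$ integral. Its weight is $\vartheta$, so $V$ depends neither on $s$ nor on the subsequence.

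\medskip
\emph{Step 3. The inequality.} As $g$ and $h$ are continuous, the coarea formula gives
\[
 \int\varphi(\eps x)\,d\mu_\eps\ge(1-\omega)\int_T\bar r(s)^3\int_{\Sigma_s}\varphi_\eps\,Q(S)\,ds,
\]
where $\omega\to0$ as $\eta\to0$ for fixed $\tau$. Add $\delta\kappa_\eps(s)$ to the integrand and apply Fatou's lemma. For a.e. $s$, Step 2 applies to a subsequence which realizes the lower limit of the integrand. Letting $\delta\to0$, then $\eta\to0$, then $\tau\to0$, we obtain from \eqref{eq:lsc} the lower bound $\frac45\int\varphi\,Q(\II)\,d\|V\|$. This is \eqref{eq:liminf}.

\medskip
\emph{Step 4. Non-vanishing.} Choose $s=s_\eps\in T$ with $\kappa_\eps(s)\le C$. Let $\varphi_i\ge0$ be lattice translates of a smooth function supported in a unit ball, with $\sum_i\varphi_i^2=1$. Put $a_i=\int_{\eps\Sigma_s}\zeta(\cdot/\eps)^2\varphi_i^2$. The Michael--Simon inequality $\|\psi\|_{L^2}\le C\int|\nabla\psi|+|H\psi|$, see \cite{SimB}, gives $\sum_i\sqrt{a_i}\le C$. On the other hand $\sum_ia_i\to2$ by \eqref{eq:area}. Thus $\max_ia_i\ge c$, and by \eqref{eq:area} some unit ball has $\vartheta_\eps$-measure at least $c/4$. We translate this ball to the origin.
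\end{proof}

\subsection{Proof of Theorem \ref{thm:gamma}}
It remains to prove (ii). As in \cite{LPR}, the construction is made along normal segments.

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Let $\ell$ be large. For $y\in\ell\Sigma$ and each of the two unit normals $n$ at $y$, let $J(t)=1+tH+t^2K$ be the area element of the parallel surfaces. There are unique $t_1=1+O(\ell^{-1})$ and $t_2=2+O(\ell^{-1})$ such that
\[
 \int_0^{t_1}J=\int_{t_1}^{t_2}J=J(t_1).
\]
Let $E$ consist of the points $y+tn$ with $0\le t<t_1$, and $F$ of those with $t_1<t<t_2$. Let $r(t)=J(t)^{-1}\int_0^twJ$. The field $r(t)n$, extended by zero, is Lipschitz with divergence $w$. Hence $\cN(E)\le\int r^2$.

From $r'=w-rJ'/J$ we find, on $(0,t_1)$ and on $(t_1,t_2)$,
\[
 \Big(wf_0(r)J-\frac16r^4J'\Big)'=(1-r^2)J+r^4\Big(\frac23\frac{J'^2}J-\frac16J''\Big).
\]
Since $r(0)=r(t_2)=0$ and $r(t_1)=1$, integration gives
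\[
 \frac43J(t_1)+\int_0^{t_2}r^2J-2\int_0^{t_1}J=\frac25\Big(\frac23H^2-\frac13K\Big)+O(\ell^{-3}).
\]
As $|\nabla t_1|\le C\ell^{-2}$, we have $P(E)=\sum_n\int_{\ell\Sigma}J(t_1)+O(\ell^{-2})$. Summing over the two normals, we get $\D(E)\le\cF(\Sigma)+O(\ell^{-1})$.

The volume $|E|=2\ell^2+O(\ell)$ is continuous in $\ell$, so it equals $2\eps^{-2}$ for some $\ell$ with $\eps\ell\to1$. Then $\vartheta_\eps\rightharpoonup\mathcal H^2|_\Sigma$, and (i) gives the reverse inequality.
\end{proof}

\section{Minimality of the shell for large $m$}
In this section $E$ is a minimizer of \eqref{minprob} and $R=(m/8\pi)^{1/2}$. Constants do not depend on $m$. We write $o(1)$ for quantities which tend to zero as $m\to\infty$, uniformly with respect to the point and to the minimizer.

We need three facts from the theory of surfaces.
\begin{itemize}
\item[(W)] Every non-zero integral $2$-varifold of finite mass with $H\in L^2$ satisfies $\int|H|^2\ge16\pi$, see \cite[Appendix A]{KS}.
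\item[(M)] For a closed surface $\Sigma$ and a ball $B_L$ of any center, Simon's monotonicity formula \cite{Sim,KS} gives $L^{-2}|\Sigma\cap B_L|\le\frac1{16}\int_\Sigma H^2+\frac1{2L}\int_{\Sigma\cap B_L}|H|$.
\item[(U)] Let $\Sigma$ be a closed connected embedded surface of area $4\pi\rho^2$, oriented outwards. Then $\int_\Sigma|S-\rho^{-1}{\rm Id}|^2\le C\int_\Sigma|\So|^2$. If $\int_\Sigma|\So|^2$ is small, $\Sigma$ has a conformal parametrization by the sphere of radius $\rho$ with conformal factor between $\frac12$ and $2$. See \cite{DM1,DM2}.
\end{itemize}
Fact (U) is stated there for smooth surfaces. By approximation, the estimate and the bi-Lipschitz equivalence with the sphere extend to $C^{1,1}$ surfaces.

We first show that minimizers are thin layers around a topological sphere.

\begin{proposition}\label{prop:structure}
We have $\D(E)=\frac{112\pi}{15}+o(1)$. For large $m$ there is a smooth embedded sphere $M$, of area $4\pi R^2(1+o(1))$, with the following properties. The signed distance $t$ to $M$, positive outside, is smooth in $\{|t|<3\}\supset\overline\Omega$. In this set $e=\nabla t$ satisfies $\nabla e=o(1)$, and:
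\begin{itemize}
\item[(i)] $\|u-U(t)\|_{C^1}=o(1)$, and $\partial E=\Gamma_+\cup\Gamma_-$, where $\Gamma_\pm$ is the normal graph over $M$ of a function $\gamma_\pm$ with $\|\gamma_\pm\mp1\|_{C^1}=o(1)$;
\item[(ii)] $A$ is continuous up to $\partial E$ from each side, and $A=w\,e\otimes e+o(1)$ in $\Omega\setminus\partial E$;
\item[(iii)] $\int_\Omega r^4|\So|^2+\int_{\partial E}\big((r-1)^2+|n-\nu|^2\big)=o(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
We argue along an arbitrary sequence of minimizers with $m=2\eps^{-2}\to\infty$, and extract subsequences freely.

\medskip
\emph{Step 1. The deficit does not concentrate.} Theorem \ref{thm:gamma} (ii) for the round sphere gives $\limsup\D(E)\le\frac{112\pi}{15}$. After translations, Proposition \ref{prop:liminf} gives a limit $V\ne0$. By $|\II|^2\ge\frac12|H|^2$ and (W),
\[
 \cF(V)\ge\frac7{15}\int|H|^2\,d\|V\|\ge\frac{112\pi}{15}.
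\]
Thus $\D(E)\to\cF(V)=\frac{112\pi}{15}$. It follows that
\begin{equation}\label{eq:nodefect}
 \sup_x\mu(B_1(x))=o(1).
\end{equation}
Indeed, suppose that $\mu(B_1(x_\eps))\ge\delta$ with $\eps x_\eps\to x_0\in\R^3\cup\{\infty\}$. Then \eqref{eq:liminf}, applied to functions $\varphi\le1$ vanishing near $x_0$, gives $\lim\D(E)\ge\cF(V)+\delta$, a contradiction.

By Lemma \ref{lem:profile}, $r^2=2\min(u,1-u)+o(1)$ everywhere. In particular all the terms in \eqref{eq:poly} are non-negative, and for large $m$ the sets $\Sigma_s$ with $s\in T=[\tau,1-\tau]$ are closed surfaces. Since $\frac7{12}\cdot\frac25\cdot32\pi=\frac{112\pi}{15}$, we deduce from \eqref{eq:poly} that, for $\tau$ small and $m$ large,
\begin{equation}\label{eq:33}
 \int_T\bar r^3\int_{\Sigma_s}H^2\,ds\le33\pi\int_T\bar r^3\,ds .
\end{equation}

\medskip
\emph{Step 2. Local limits.} By Proposition \ref{prop:exist} and Lemma \ref{lem:profile}, the sets $E$ are $\Lambda$-minimizers of the perimeter in unit balls, with $\Lambda$ independent of $m$. Translate an arbitrary point of $\Omega$ to the origin. Then $E\to E_\infty$ in $L^1_{\rm loc}$, and $u\to u_\infty$ in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$. The density estimates for $\Lambda$-minimizers \cite{Mag} and Proposition \ref{prop:pot} (ii) show that $E_\infty$ and $u_\infty$ are not both trivial.

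By \eqref{eq:nodefect} and Lemma \ref{lem:profile}, we have $0\le u_\infty\le1$, $|\nabla u_\infty|=\bar r(u_\infty)$ and $z\to0$ in $L^1_{\rm loc}$. Hence $E_\infty=\{u_\infty>\frac12\}$ a.e., and $-\Delta u_\infty=1$ in this set. In particular $\{u_\infty=1\}$ is negligible.

Since $|\nabla n|^2=|S|^2+|b|^2/r^2$, \eqref{eq:mu} shows that the limit of $n$ is constant on each component of $\{0<u_\infty<1\}$. On such a component $u_\infty=U(n\cdot x-c)$ with $0<n\cdot x-c<2$. The component is open and closed in this slab, so it is the whole slab. By analytic continuation in $E_\infty$, the slabs come in pairs. Thus $u_\infty$ is a sum of one or more parallel copies of $U$ with non-overlapping supports.

Suppose that there were two copies. Then for large $L$ and all $s\in T$ we would have $\liminf|\Sigma_s\cap B_L|\ge3\pi L^2$. Integrate (M) against $\bar r^3ds$ on $T$, and use \eqref{eq:33} and \eqref{eq:nodefect}. This gives $3\pi\le\frac{33\pi}{16}$, which is false. So there is exactly one copy.

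\medskip
\emph{Step 3. Regularity.} By the regularity theory for $\Lambda$-minimizers \cite{Mag,CL}, $\partial E$ converges locally in $C^{1,\gamma}$, for some $\gamma>0$, to the two planes bounding $E_\infty$. Near the two planes bounding $\{u_\infty>0\}$, the function $u$ solves $\Delta u=\chi_{\{u>0\}}$ and converges uniformly to a half-space solution. By Caffarelli's theorem \cite{Caf}, $\partial\Omega$ is a graph there, with bounded $C^{1,\gamma}$ norm.

Locally, each $\partial_iu$ is then the sum of a bounded harmonic function and of a single layer potential, with $C^{0,\gamma}$ density, on a $C^{1,\gamma}$ surface. By the Schauder estimates for such potentials \cite{Mir}, $A$ is uniformly H\"older continuous in $E$ and in $F$, up to the boundary. Since $u$ converges smoothly away from the four planes, $A$ converges uniformly in each phase.

In $\{u>\frac34\}$, the largest eigenvalue of $A$ is therefore simple. Let $M$ be the set of points of $\{u>\frac34\}$ where $\nabla u$ is orthogonal to the corresponding eigenvector. By the implicit function theorem, $M$ converges locally smoothly to the central plane of $E_\infty$. The point of $\Omega$ chosen in Step 2 was arbitrary. Hence $M$ is a smooth closed embedded surface, the claims on $t$ and $e$ hold, and so do (i) and (ii). Also $2|M|=m(1+o(1))$.

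\medskip
\emph{Step 4. Topology.} Each component of $M$ is two-sided, so it gives two components of $\Sigma_s$ for $s\in T$. By (W) and \eqref{eq:33}, $M$ is connected. Moreover $\int_{\Sigma_s}H^2\ge32\pi$. Letting $\tau\to0$, we get $\frac7{12}\int r^4H^2\ge\frac{112\pi}{15}-o(1)$. All the other terms of \eqref{eq:poly} thus tend to zero, which is (iii). By (iii) and (U), the components of a suitable level set are spheres, and so is $M$.
\end{proof}

We next describe the radial competitors. We treat the outer and the inner half of a shell together by using a signed radius $\rho$. Thus $x=\rho n$ and $S=\Pi/\rho$, with $\rho>0$ in the outer half and $\rho<0$ in the inner half. The equation $\dv(rn)=w$ says that $\rho^2r-w\rho^3/3$ is constant in each phase. Equivalently,
\begin{equation}\label{eq:ode}
 \frac{d\rho}{dr}=\frac1\beta,\qquad\beta=w-\frac{2r}\rho .
\end{equation}

Given $\rho_0$ with $|\rho_0|$ large and $r_0$ close to $1$, solve \eqref{eq:ode} on $[0,2]$ with $\rho(r_0)=\rho_0$, for $w=1$ and for $w=-1$. Restricted to $[0,r_0]$, the two solutions describe a half-shell whose interface has radius $|\rho_0|$ and carries a field of strength $r_0$. In the phase $w=1$, the field vanishes at the radius
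\[
 a(\rho_0,r_0)=|\rho_0^3-3\rho_0^2r_0|^{1/3}.
\]
Since $\frac7{12}H^2=\frac73K$ on spheres, the contribution of this half-shell to \eqref{eq:poly} is
\begin{equation}\label{eq:radial}
 \cR(\rho_0,r_0)=8\pi\rho_0^2\Big(\frac23-f_0(r_0)\Big)+\frac{28\pi}3\sum_{w=\pm1}\int_0^{r_0}\frac{r^4}{|\beta|}\,dr .
\end{equation}
The last term is a smooth function of $(1/\rho_0,r_0)$ near $(0,1)$. An outer and an inner half-shell with the same value of $a$ glue to a screened field. By minimality of $E$, for $\rho'_-<0<\rho'_+$,
\begin{equation}\label{eq:compare}
 \D(E)\le\sum_{j=\pm}\cR(\rho_j',r_j')\quad\text{if}\quad a(\rho'_+,r'_+)=a(\rho'_-,r'_-)\ \text{ and }\ 4\pi\sum_{j=\pm}r_j'\rho_j'^2=m .
\end{equation}

To the minimizer $E$ we associate, for $j=\pm1$, the parameters
\[
 \rho_j=j\Big(\frac{|\Gamma_j|}{4\pi}\Big)^{1/2}=jR(1+o(1)),\qquad r_j=\frac1{|\Gamma_j|}\int_{\Gamma_j}r\,n\cdot\nu .
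\]
The divergence theorem gives $4\pi\sum_jr_j\rho_j^2=m$, and Proposition \ref{prop:structure} (iii) gives $R(r_j-1)=o(1)$.

Let $\Omega_{j,w}$ be the part of the open phase $w=\pm1$ where $j\,\sigma\cdot e>0$. Since $\partial_e(\sigma\cdot e)=w+o(1)$, these four sets cover $\Omega$ up to a null set. On $\Omega_{j,w}$ we define the functions $\rho$ and $\beta$ by evaluating at $r(x)$ the solution of \eqref{eq:ode} with $\rho(r_j)=\rho_j$. We set
\[
 \hat S=S-\Pi/\rho,\qquad\xi=\operatorname{tr}\hat S,\qquad q=r|\hat S|+|b|,
\]
and introduce two measures of the distance from radial symmetry:
\begin{align*}
 \cX&=\int_\Omega\big(r^4|\So|^2+r^2|b|^2\big)+\sum_j\int_{\Gamma_j}(r-r_j)^2+|n-\nu|^2,\\
 \cY&=\int_\Omega r^2q^2+\sum_j\int_{\Gamma_j}(r-r_j)^2+|n-\nu|^2 .
\end{align*}
Both $q$ and $\cY$ are bounded. The main estimate is the following. It is proved in Section \ref{sec:key}.

\begin{proposition}\label{prop:key}
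For large $m$:
\begin{itemize}
\item[(i)] $\displaystyle\int_{\Omega_{j,w}}r^4K=4\pi\int_0^{r_j}\frac{r^4}{|\beta|}\,dr+o(1)\cY$ for all $j$ and $w$;
\item[(ii)] $\cY\le C\cX$;
\item[(iii)] $|a(\rho_+,r_+)-a(\rho_-,r_-)|\le CR\,\cY$, and $E$ is a spherical shell if $\cY=0$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:shell}]
On $\Gamma_j$ we have $r=1+o(1)$. By uniform concavity of $f_0$ near $1$,
\[
 \frac23-f_0(r)\,n\cdot\nu\ge\frac23-f_0(r_j)-f_0'(r_j)(r-r_j)+c(r-r_j)^2+c|n-\nu|^2 .
\]
After integration the linear term can be absorbed, because $f_0'(r_j)=o(1)$ and $\int_{\Gamma_j}(r-r_j)=\frac12\int_{\Gamma_j}r|n-\nu|^2$. Using $\frac7{12}H^2\ge\frac73K$ in \eqref{eq:poly} and then Proposition \ref{prop:key} (i), we find
\begin{equation}\label{eq:lower}
 \D(E)\ge\sum_j\cR(\rho_j,r_j)+c\cX-o(1)\cY .
\end{equation}

The radius $a$ is an increasing function of $|\rho_0|$, with derivative $1+o(1)$. Since $4\pi\sum_jr_j\rho_j^2=m$, the intermediate value theorem gives radii $\rho_j'$ which satisfy the constraints in \eqref{eq:compare} with $r_j'=r_j$, and whose common value of $a$ lies between $a(\rho_+,r_+)$ and $a(\rho_-,r_-)$. By Proposition \ref{prop:key} (iii), $|\rho'_j-\rho_j|\le CR\,\cY$. Between $\rho_j$ and $\rho_j'$, \eqref{eq:radial} gives
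\[
 R\,|\partial_{\rho_0}\cR|\le CR^2(r_j-1)^2+C/R=o(1).
\]
Hence \eqref{eq:compare} yields $\D(E)\le\sum_j\cR(\rho_j,r_j)+o(1)\cY$. Together with \eqref{eq:lower}, this gives $\cX\le o(1)\cY$. By Proposition \ref{prop:key} (ii), $\cY=0$ for large $m$, and so $E$ is a spherical shell.

It remains to prove uniqueness. In terms of $x_j=|\rho_j'|/\sqrt m$, the constraints in \eqref{eq:compare} read
\[
 4\pi\sum_jr_j'x_j^2=1,\qquad x_+^3-x_-^3=\frac3{4\pi\sqrt m}.
\]
They determine $x_\pm$ as smooth functions of $(r'_+,r'_-,m^{-1/2})$ near $(1,1,0)$. Let $\Xi_m(r'_+,r'_-)$ be the corresponding value of $\sum_j\cR(\rho'_j,r'_j)$. Since $\cY=0$, \eqref{eq:compare} and \eqref{eq:lower} show that $(r_+,r_-)$ minimizes $\Xi_m$ in a fixed neighborhood of $(1,1)$. As $m\to\infty$,
\[
 \frac1m\,\Xi_m\to\frac2{r'_++r'_-}\sum_j\Big(\frac23-f_0(r_j')\Big)\qquad\text{in }C^2 .
\]
The limit has a positive definite Hessian at $(1,1)$. Thus $(r_+,r_-)$, and with it the two radii, are uniquely determined for large $m$. Existence and the asymptotic formulas follow from Propositions \ref{prop:exist} and \ref{prop:structure}.
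\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}
In $\Omega_{j,w}$ the function $u$ is smooth. By \eqref{eq:basic} and \eqref{eq:ode},
\begin{equation}\label{eq:rho}
 \alpha=\beta-r\xi,\qquad\nabla\rho=n+O(q),\qquad K=\frac1{\rho^2}+\frac\xi\rho+\det\hat S,\qquad\dv\frac n{\rho^2}=\frac{w\xi}{\beta\rho^2}.
\end{equation}
Determinants and cofactors of $S$ and $\hat S$ are taken on $n^\perp$. We use the vector fields
\begin{gather*}
 Y=\frac{w\sigma-A\sigma}{r^2}=Hn-\frac br,\qquad Z=\frac{(\cof A)\,n}{r^2}=Kn-\frac{(\cof S)\,b}r,\\
 W=Z-\frac Y\rho+\frac n{\rho^2}=(\det\hat S)\,n-\frac{(\cof\hat S)\,b}r .
\end{gather*}
The computation \eqref{eq:null} with $h=r^{-2}$ and $g=0$ gives $\dv Y=2K$. Piola's identity, applied to the divergence-free field $p\mapsto p/|p|^3$, gives $\dv Z=0$. Therefore
\begin{equation}\label{eq:divW}
 \dv W=-\frac2\rho\det\hat S+\frac1{\rho^2}(\nabla\rho-n)\cdot\Big(\xi n-\frac br\Big)=O\Big(\frac{q^2}{Rr^2}\Big).
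\end{equation}

By Proposition \ref{prop:structure} (ii), $\cof A=o(1)$. So $r^2|Z|$ and $r^2|W|$ are $o(1)$. Also $r^2|W|\le Cq^2$ and $Z-\rho^{-2}n=W+\rho^{-1}(\xi n-b/r)$. Taking the geometric mean of the two bounds on $r^2|W|$, we obtain
\begin{equation}\label{eq:small}
 r^2|W|+r^2|Z-\rho^{-2}n|\le o(1)\,q .
\end{equation}

The first lemma allows us to ignore the middle of the layer, where $n$ turns quickly.

\begin{lemma}\label{lem:div}
Let $X$ be a smooth vector field in $\Omega_{j,w}$, continuous up to $\Gamma_j$. Assume that $|X|\le o(1)r^3$ and $\dv X=k+o(1)r^2q^2$, where $|k|\le o(1)r^2$. Then
\[
 \int_{\Omega_{j,w}}k=w\int_{\Gamma_j}X\cdot\nu+o(1)\cY .
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth function of $|n\cdot e|$, equal to $0$ below $\frac14$ and to $1$ above $\frac12$. Then $|\nabla\zeta|\le C/r$. On $\{|n\cdot e|<\frac12\}$ we have $|\Pi A|\ge|\Pi e|-o(1)\ge\frac12$, and thus $q\ge c$. Hence $\dv(\zeta X)=k+o(1)r^2q^2$ in all of $\Omega_{j,w}$.

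On $\Gamma_j$ we have $\zeta=1$, and the outer normal of $\Omega_{j,w}$ is $w\nu$. Near any other boundary point where $r>0$, we have $\zeta=0$. It remains to cut off the region $\{r<\delta\}$ with a function of $r$. Since $r$ is Lipschitz, this costs at most $C\delta^2|\Omega|$, and we let $\delta\to0$.
\end{proof}

Let $\cA_j$ be the component of $\{\frac1{16}\le u\le\frac{15}{16}\}$ which contains $\Gamma_j$. In $\cA_j$ we have $r\ge\frac13$ and $n=je+o(1)$. Moreover $\{r\ge\frac12\}\subset\cA_+\cup\cA_-$. The surfaces $\Sigma^j_s=\Sigma_s\cap\cA_j$ are $C^{1,1}$ graphs over $M$ with small slope.

By Proposition \ref{prop:structure} (iii) and (U), one of these graphs is bi-Lipschitz equivalent to the sphere of radius $R$, with a uniform constant. The same is then true of all of them. Hence the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
 \int|\varphi-\operatorname{mean}\varphi|^2\le CR^2\int|\nabla\varphi|^2
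\end{equation}
holds on each $\Sigma_s^j$. It also holds on $\cA_j\cap E$, which is uniformly bi-Lipschitz equivalent to $M\times[0,1]$.

\begin{lemma}\label{lem:ext}
There is a Lipschitz function $\phi_j$, supported in the collar $\{|t-\gamma_j|<\frac1{10}\}$, such that $|\phi_j|\le\frac12$, $\phi_j=r-r_j$ on $\Gamma_j$, and $\|\phi_j\|_{H^1}^2\le C\cY$.
\end{lemma}

\begin{proof}
For $w=\pm1$, let $G_w(r)=\int_{r_j}^rs/\beta(s)\,ds$. In each half of the collar set $v=u+G_w(r)$. By \eqref{eq:rho}, $\nabla v=r(\nabla\rho-n)=O(q)$.

Let $\iota$ be the reflection $t\mapsto2\gamma_j-t$ along the normals of $M$. It is uniformly bi-Lipschitz. On the half of the collar contained in $E$, the function $v-v\circ\iota$ has Dirichlet integral at most $C\cY$. Its trace on $\Gamma_j$ is $G(r)$, where $G=G_1-G_{-1}$. The function $G$ vanishes at $r_j$ and is uniformly bi-Lipschitz on $[\frac12,2]$. Hence $\|v-v\circ\iota\|^2_{H^1}\le C\cY$.

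Choose a uniformly Lipschitz $\Theta$ with $|\Theta|\le\frac12$ and $\Theta(G(s))=s-r_j$ for $|s-1|\le\frac14$. We multiply $\Theta(v-v\circ\iota)$ by a cut-off in $t-\gamma_j$ and extend the result by reflection.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
\emph{Step 1. Proof of (i).} Define functions of $r$ by $\psi(0)=\Psi(0)=0$ and
\[
 \psi'=\frac{w\psi-r^5}{\beta^2\rho},\qquad\Psi'+\psi'=\frac{r^4}\beta .
\]
Then $|\psi'|\le Cr^5/R$ and $|\Psi'|\le Cr^4$. Let $X=\Psi(r)Z+\psi(r)\rho^{-2}n$. By \eqref{eq:basic} and \eqref{eq:rho},
\begin{align*}
 \dv X&=\frac{r^4}\beta\alpha K-\psi'\alpha(K-\rho^{-2})+\Psi'\,b\cdot Z+\frac{w\psi\xi}{\beta\rho^2}\\
 &=r^4K-\frac{r^5\xi}\beta(K-\rho^{-2})+\Psi'\,b\cdot Z-\psi'\Big(\alpha\det\hat S-\frac{r\xi^2}\rho\Big).
\end{align*}
In the second line, the terms linear in $\xi$ have cancelled by the choice of $\psi$. Since $K-\rho^{-2}=n\cdot(Z-\rho^{-2}n)$ and $b\cdot Z=b\cdot(Z-\rho^{-2}n)$, \eqref{eq:small} gives $\dv X=r^4K+o(1)r^2q^2$. So Lemma \ref{lem:div} applies with $k=r^4K$.

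To compute the flux through $\Gamma_j$, write
\[
 X=\Psi(r_j)Z+\psi(r_j)\rho_j^{-2}n+\omega(r)n+\big(\Psi(r)-\Psi(r_j)\big)(Z-\rho^{-2}n),
\]
where $\omega(r_j)=0$ and $\|\omega\|_{C^2}\le CR^{-2}$. We treat the four terms in turn.

Since $\dv Z=0$, the flux of $Z$ through $\Gamma_j$ equals its flux through a level set $\Sigma_s^j$ contained in $\Omega_{j,w}$. This is $\int_{\Sigma_s^j}K=4\pi$ by the Gauss--Bonnet theorem.

The flux of $\rho_j^{-2}n$ is $4\pi+O(R^{-2}\cY)$.

The flux of $\omega(r)n$ is $O(R^{-2}\cY)$. This follows from Taylor's formula, because $\int_{\Gamma_j}(r-r_j)\,n\cdot\nu=\frac{r_j}2\int_{\Gamma_j}|n-\nu|^2$.

For the last term, let $\phi=\Psi(r_j+\phi_j)-\Psi(r_j)$. By \eqref{eq:small}, \eqref{eq:rho} and Lemma \ref{lem:ext},
\[
 w\int_{\Gamma_j}\phi\,(Z-\rho^{-2}n)\cdot\nu=\int_{\Omega_{j,w}}\nabla\phi\cdot(Z-\rho^{-2}n)-\phi\,\frac{w\xi}{\beta\rho^2}=o(1)\cY .
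\]
Altogether $\int_{\Omega_{j,w}}r^4K=4\pi w(\Psi+\psi)(r_j)+o(1)\cY$. This is (i), since $w\beta=|\beta|$.

\medskip
\emph{Step 2. Control of $\hat S$ in $\cA_j$.} The function $\rho$ jumps across $\Gamma_j$. We remove the jump by setting, in each phase,
\[
 \tilde\rho=\rho(r)-\rho(r_j+\phi_j)+\rho_j .
\]
Then $\tilde\rho=\rho_j+O(1)$ is Lipschitz in $\cA_j$ and equals $\rho_j$ on $\Gamma_j$. By \eqref{eq:rho} and Lemma \ref{lem:ext},
\[
 \int_{\cA_j}|\tilde\rho-\rho|^2+|\nabla\tilde\rho-n|^2\le C\cY .
\]
Since $|\cA_j|\le CR^2$, the $L^1(\cA_j)$ norm of $\dv(\tilde\rho^{-2}n)=\tilde\rho^{-2}(H-2\partial_n\tilde\rho/\tilde\rho)$ is at most $CR^{-1}\cY^{1/2}$. Comparing the fluxes through $\Sigma_s^j$ and $\Gamma_j$, we obtain
\[
 \int_{\Sigma_s^j}\tilde\rho^{-2}=4\pi+O(R^{-1}\cY^{1/2}).
\]
Let $\ell_s=j(|\Sigma_s^j|/4\pi)^{1/2}$. The mean of $\tilde\rho^{-2}$ on $\Sigma_s^j$ is thus $\ell_s^{-2}+O(R^{-3}\cY^{1/2})$. We apply \eqref{eq:poincare} to $\tilde\rho^{-2}$, noting that the tangential gradient of $\tilde\rho$ is bounded by $|\nabla\tilde\rho-n|$. For a.e. $s$ this gives
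\[
 \int_{\Sigma_s^j}|\tilde\rho^{-1}-\ell_s^{-1}|^2\le CR^2\int_{\Sigma_s^j}|\tilde\rho^{-2}-\ell_s^{-2}|^2\le\frac C{R^2}\Big(\cY+\int_{\Sigma_s^j}|\nabla\tilde\rho-n|^2\Big).
\]
By (U), $\int_{\Sigma_s^j}|S-\Pi/\ell_s|^2\le C\int_{\Sigma_s^j}|\So|^2$. Integrating in $s$, we conclude that
\begin{equation}\label{eq:band}
 \int_{\cA_j}|\hat S|^2\le C\cX+CR^{-2}\cY .
\end{equation}

\medskip
\emph{Step 3. Proof of (ii).} Let $\theta$ be smooth, with $\theta(r)=r^5$ for $r\le\frac12$ and $\theta(r)=0$ for $r\ge\frac34$. We have $\nabla r=wn+O(q+R^{-1})$. By \eqref{eq:divW}, \eqref{eq:small} and $r^2|W|\le Cq^2$,
\[
 \dv(\theta(r)W)=w\,\theta'(r)\det\hat S+o(1)r^2q^2 .
\]
This field vanishes on $\Gamma_j$, so Lemma \ref{lem:div} gives $\int_{\Omega_{j,w}}\theta'(r)\det\hat S=o(1)\cY$. By \eqref{eq:band},
\[
 \int_{\Omega\cap\{r\le1/2\}}r^4\det\hat S\le C\cX+o(1)\cY .
\]
Now $|\hat S|^2=2|\So|^2+2\det\hat S$. Using \eqref{eq:band} once more on $\{r\ge\frac12\}$, we find $\cY\le C\cX+o(1)\cY$. This proves (ii).

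\medskip
\emph{Step 4. Proof of (iii).} In $\cA_j\cap E$ consider the map $y(x)=x-\rho n$, which is constant for a radial configuration. We have
\[
 Dy=-\rho\hat S-\frac\rho r\,b\otimes n-n\otimes(\nabla\rho-n)=O(Rq).
\]
By \eqref{eq:poincare} and the trace inequality, there is a point $y_j$ with $\int_{\Gamma_j}|y-y_j|^2\le CR^4\cY$. Let $\hat x=(x-y_j)/|x-y_j|$. Since $x-y_j=\rho n+(y-y_j)$, we have $|\hat x-jn|\le2|y-y_j|/|\rho|$. Hence
\[
 \int_{\Gamma_j}|\hat x-j\nu|^2\le CR^2\cY .
\]
Let $O_j$ be the bounded region enclosed by $\Gamma_j$. Its outer normal is $j\nu$. As in \cite{FJ}, the divergence theorem, rearrangement and the isoperimetric inequality give
\[
 |\Gamma_j|-\frac12\int_{\Gamma_j}|\hat x-j\nu|^2=\int_{O_j}\frac2{|x-y_j|}\le4\pi\Big(\frac{3|O_j|}{4\pi}\Big)^{2/3}\le|\Gamma_j|.
\]
Thus $\frac3{4\pi}|O_j|=|\rho_j|^3+O(R^3\cY)$. Since $|O_+|-|O_-|=m=4\pi\sum_jr_j\rho_j^2$, we obtain
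\[
 a(\rho_+,r_+)^3-a(\rho_-,r_-)^3=\rho_+^3-|\rho_-|^3-\frac{3m}{4\pi}=O(R^3\cY).
\]
This is the inequality in (iii).

Finally assume that $\cY=0$. Then $y=y_j$ in $\cA_j\cap E$ and $\rho=\rho_j$ on $\Gamma_j$. So $\Gamma_j$ is a sphere centered at $y_j$, and $(x-y_j)\times\nabla u=0$ in $\cA_j\cap E$. As $u$ is analytic in the connected set $E$, this holds in all of $E$, for both values of $j$. Subtracting, we get $(y_+-y_-)\times\nabla u=0$ in $E$. Since $\nabla u$ takes every direction, $y_+=y_-$.
\end{proof}

\end{document}
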